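\documentclass[journal,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}

\newcommand{\Pro}{\mathsf{P}}
\newcommand{\Exp}{\mathsf{E}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\myremark}{\medskip\noindent\underline{\textbf{Remark}}: }

\begin{document}

\title{Reliable Relay Networks With Optimal Redundancy\\ and Arbitrary Error Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The relay model of Moore and Shannon is studied, in which a Boolean function is computed by a two-terminal network whose contacts fail independently with fixed probabilities. Their construction of 1956 turns any network with $s$ contacts into a reliable one with $O(s\log^2 s)$ contacts, whereas the standard lower bounds for noisy computation give only $\Omega(s\log s)$. It is shown that the optimal worst-case size is $\Theta(s\log^2 s)$. The lower bound applies to networks of any topology, with free wires and rectifiers, even when the failure probabilities are known exactly. The optimal size is determined uniformly in the two error levels, which may be arbitrarily unequal. Moreover, for every read-once formula, replacing each contact by a suitably shaped grid is shown to be optimal, up to a constant factor, among all networks. In particular, the parity of $n$ bits needs $\Theta(n\log^2 n)$ contacts and their disjunction needs $\Theta(n\log n\log\log n)$. These results rest on a theorem according to which every reliable network must divide its two error budgets among the sensitive variables. Finally, for series-parallel networks and failure probabilities that are only bounded from above, parity is shown to need $\Theta(n^2\log^2 n)$ contacts, so that the same factor multiplies a superlinear complexity.
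\end{abstract}

\section{Introduction}
A relay network is a graph with two terminals whose edges are contacts, each operated by one input bit. Its output is $1$ when the closed contacts connect the terminals. Moore and Shannon \cite{MS} studied such networks when every contact may fail, independently of the others, by closing when it should be open or by opening when it should be closed. Their model and the noisy-gate model of von Neumann \cite{vN} are the two classical models of reliable computation with unreliable components. In both, the basic quantity is the \emph{redundancy}, i.e., the factor by which the number of components must grow because of the failures.

For the emulation of a single relay, with probability at most $\alpha$ of wrongly conducting and at most $\beta$ of wrongly not conducting, it is shown in \cite{MS} that $\Omega(|\log\alpha|\,|\log\beta|)$ contacts are necessary and that this order is attained when $\alpha=\beta$. For series-parallel networks, corresponding results are due to Valiant \cite{Val} and Boppana \cite{Bop}. Our first goal is to determine the optimal order for \emph{all} $\alpha$ and $\beta$. It is $\Phi(|\log\alpha|,|\log\beta|)$, where
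\begin{equation}\label{Phi}
\Phi(a,b)\equiv ab+a\log a+b\log b,\qquad a,b\ge 1 .
\end{equation}
This step is elementary. We need it because very unequal error levels arise inside a large network even when the network as a whole only has to be correct with probability $2/3$.

Our second and main goal is to determine the redundancy of networks with \emph{many} relays. If each of the $s$ contacts of a network is emulated with error probability $1/(3s)$, one obtains a reliable network with $O(s\log^2 s)$ contacts. The lower bound for one relay does not show that this is necessary, since a reliable network need not consist of separately reliable parts.

For noisy gates, the analogous worst-case question has a well-known answer. Size $O(s\log s)$ suffices \cite{vN,DO,Pip}, and this order is necessary for parity \cite{PST}. More generally, a function of sensitivity $k$ needs $\Omega(k\log k)$ noisy gates, or non-adaptive noisy readings of its inputs \cite{GG,RS}. Since contacts are such readings, this bound applies to relay networks as well. However, no argument that only counts readings can give more, because $O(n\log n)$ of them determine all $n$ inputs. Pippenger and Lin \cite{PL} proved an $\Omega(n\log^2 n)$ bound for unreliable switching networks with $n$ input and $n$ output terminals, such as superconcentrators. That bound concerns routing among many terminals, and not the computation of one bit. To the best of our knowledge, the gap between $\log s$ and $\log^2 s$ for the redundancy of relay networks has remained open.

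We close this gap by showing that the optimal worst-case size is
\[
\Theta\Big(s\,\Phi\big(\log(s/\alpha),\log(s/\beta)\big)\Big),
\]
uniformly in $s,\alpha,\beta$. For constant error levels this is $\Theta(s\log^2 s)$. We also determine the optimal size, up to a constant factor, for \emph{every} read-once formula, and for the symmetric functions that are periodic apart from a bounded number of extreme weights. For an arbitrary function of sensitivity $k$, we raise the lower bound to $\Omega(k\log k\log\log k)$, which is best possible.

All these lower bounds follow from one theorem. At each input, we assign to every variable a share of the error probability, namely the variance of the linear regression of the output on the number of closed contacts of that variable. By orthogonality, the shares add up to at most the error probability. By the monotonicity of connectivity, a variable with small shares must, for some state of the other contacts, operate a very reliable emulation of a single relay.

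The paper is organized as follows. In Section \ref{sec:form} we formulate the problem, and in Section \ref{sec:single} we treat a single relay. In Section \ref{sec:many} we state the general upper and lower bounds, and in Section \ref{sec:opt} we derive the optimality results. In Section \ref{sec:gen} we discuss generalizations, and in Section \ref{sec:conc} we conclude. The longer proofs are collected in Appendices \ref{app:single}--\ref{app:sp}.

Logarithms are natural, $[n]\equiv\{1,\ldots,n\}$, and $|x|$ is the number of ones in $x\in\{0,1\}^n$. Unless otherwise stated, the positive constants $c,C$, as well as those implicit in $O,\Omega,\Theta$, depend only on the two failure probabilities of a contact. The function $\Phi$ is increasing in each argument and, since $a+b\le 2ab$ for $a,b\ge1$,
\begin{equation}\label{doubling}
\Phi(3a,3b)\le 16\,\Phi(a,b).
\end{equation}

\section{Relay networks}\label{sec:form}
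\subsection{Problem formulation}
A \emph{network} is a finite multigraph with two distinguished vertices, the source and the sink, and with edges of two kinds:
\begin{itemize}
\item \emph{contacts}, which are undirected and labeled by a literal, $x_i$ or $\bar x_i$, where $i\in[n]$,
\item \emph{wires}, which always conduct and may be either undirected or directed (rectifiers).
\end{itemize}
The \emph{size} of a network is its number of contacts. By a \emph{path} we mean a simple path from the source to the sink that respects all directions, and we identify it with its set of contacts. A \emph{cut} is a set of contacts that meets every path. The network \emph{conducts} if all contacts of some path are closed, and we denote by $F$ the indicator of this event.

Given an input $x\in\{0,1\}^n$, a contact is \emph{true} or \emph{false} according to the value of its literal. A network \emph{represents} $f:\{0,1\}^n\to\{0,1\}$ if it has a path of true contacts exactly when $f(x)=1$. We denote by $\cL(f)$ the smallest size of such a network.

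We fix $p,q\in(0,1)$ with $p+q<1$. Under $\Pro_x$, the states of the contacts are independent, each false contact is closed with probability $p$, and each true contact is open with probability $q$. Throughout the paper, $\alpha,\beta\in(0,1/3]$. We denote by $\cN(f;\alpha,\beta)$ the family of networks for which
\[
\Pro_x(F=1)\le\alpha \ \text{ whenever } f(x)=0,
\qquad
\Pro_y(F=0)\le\beta \ \text{ whenever } f(y)=1,
\]
and by $\cL(f;\alpha,\beta)$ the smallest size in this family.

\myremark A member of $\cN(f;\alpha,\beta)$ may be tuned to the exact values of $p$ and $q$, and it need not represent $f$. Our lower bounds in Sections \ref{sec:single}--\ref{sec:opt} allow for this. On the other hand, our constructions introduce no rectifiers and remain valid when the failure probabilities are smaller than $p$ and $q$.

\subsection{Length and width}
A network is \emph{non-trivial} if $F$ is not constant. Following \cite{MS}, we then define its \emph{length} as the smallest number of contacts in a path and its \emph{width} as the smallest number of contacts in a cut. We set
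\[
\epsilon\equiv\min\{p,q\},\qquad \lambda\equiv|\log\epsilon|,
\]
so that every contact is closed with probability in $[\epsilon,1-\epsilon]$, whatever the input. The next proposition refines the length--width argument of \cite{MS}, by using all of the disjoint cuts and paths instead of the smallest ones.

\begin{proposition}\label{prop:lw}
Consider a non-trivial network of size $m$, length $l$ and width $w$. Let $\Pro'$ and $\Pro''$ be two laws under which the contacts are independent and closed with probabilities in $[\epsilon,1-\epsilon]$, and set $U\equiv\Pro'(F=1)$ and $V\equiv\Pro''(F=0)$. Then
\begin{align}
l&\ge\frac{|\log U|}{\lambda}, & m&\ge\frac{l}{\lambda}\,\log\frac{l\,(1-V)}{V},\label{lw1}\\
w&\ge\frac{|\log V|}{\lambda}, & m&\ge\frac{w}{\lambda}\,\log\frac{w\,(1-U)}{U}.\label{lw2}
\end{align}
\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:single}.
\end{IEEEproof}

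\section{A single relay}\label{sec:single}
In this section $n=1$ and $f$ is the identity function, $\mathrm{id}$.

\subsection{Description}
We use a rectangular variant of the hammock networks of \cite{MS}. Fix an integer $k_0$ with $4\,(p/(1-q))^{k_0}\le1/20$, and set $r_0\equiv\lceil3(1-q)^{-k_0}\rceil$. A \emph{cell} consists of $r_0$ parallel branches, each with $k_0$ contacts in series, all labeled by the same literal. A false cell conducts with probability at most $r_0\,p^{k_0}\le1/20$, and a true cell fails to conduct with probability at most $e^{-3}<1/20$.

For $a,b\ge1$, we set
\begin{equation}\label{dims}
l\equiv\lceil 2a+\log b+2\rceil,\qquad w\equiv\lceil 2b+\log a+2\rceil .
\end{equation}
The network $H(a,b)$ is obtained from the square grid on $\{0,\ldots,l\}\times[w]$ by contracting the first column to the source and the last column to the sink, and by replacing each remaining edge with a cell.

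\subsection{Analysis}
\begin{theorem}\label{thm:single}
\begin{enumerate}
\item[(i)] For any $a,b\ge1$, the network $H(a,b)$ has size $O(\Phi(a,b))$. It conducts with probability at most $e^{-a}$ when its literal is false, and with probability at least $1-e^{-b}$ when its literal is true.
\item[(ii)] Uniformly in $\alpha$ and $\beta$,
\[
\cL(\mathrm{id};\alpha,\beta)=\Theta\big(\Phi(|\log\alpha|,|\log\beta|)\big).
\]
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:single}.
\end{IEEEproof}

\myremark The term $a\log a$ in \eqref{Phi} dominates when $b$ is much smaller than $\log a$. It reflects the fact that a long network needs logarithmic thickness in order to conduct at all. For rectangles in the square lattice, this phenomenon is known from percolation theory \cite{Gri}.

\section{Networks with many relays}\label{sec:many}
\subsection{Error control by substitution}
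The following proposition is the contact-by-contact substitution of \cite{MS}, with two separate error levels for each contact.

\begin{proposition}\label{prop:sub}
Suppose that a network represents $f$, and that its contacts are given numbers $a_e,b_e\ge1$ such that
\begin{itemize}
\item every $x\in f^{-1}(0)$ has a cut $K$ of false contacts with $\sum_{e\in K}\exp(-a_e)\le\alpha$,
\item every $y\in f^{-1}(1)$ has a path $P$ of true contacts with $\sum_{e\in P}\exp(-b_e)\le\beta$.
\end{itemize}
Then $\cL(f;\alpha,\beta)\le C\sum_e\Phi(a_e,b_e)$.
\end{proposition}
\begin{IEEEproof}
Replace each contact $e$ by a copy of $H(a_e,b_e)$ with the same literal. If $f(x)=0$, the new network can conduct only if one of the copies in $K$ does. If $f(y)=1$, it can fail to conduct only if one of the copies in $P$ fails to. The claim follows from Theorem \ref{thm:single}(i) and the union bound.
\end{IEEEproof}

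\myremark Dividing the two global error levels separately, and then applying a one-dimensional solution that is optimal for arbitrarily unequal levels, is also the scheme used for multiple testing in \cite{XF}. There, the procedures are by definition applied to each coordinate separately. Here no such restriction is imposed, and the main task is to show that little can be gained without it.

\subsection{A lower bound for arbitrary networks}
We call $(x,y)$ a \emph{sensitive pair of $f$ in direction $i$} if $f(x)=0$, $f(y)=1$, and $x,y$ differ only in coordinate $i$. The main result of this work is that every reliable network divides its error budgets among the sensitive pairs, and pays for each pair the price of a single relay.

\begin{theorem}\label{thm:main}
Consider any network in $\cN(f;\alpha,\beta)$, and let $m_i$ be the number of its contacts that are labeled by $x_i$ or $\bar x_i$. Then there are positive numbers $\xi(x,y)$ and $\eta(x,y)$, indexed by the sensitive pairs of $f$, such that
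\begin{equation}\label{budget}
\sum_y\xi(x,y)\le\alpha\quad\text{for every }x,\qquad
\sum_x\eta(x,y)\le\beta\quad\text{for every }y,
\end{equation}
and, for every sensitive pair $(x,y)$ in direction $i$,
\begin{equation}\label{price}
m_i\ge c\,\Phi\big(|\log\xi(x,y)|,\,|\log\eta(x,y)|\big).
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:main}.
\end{IEEEproof}

\myremark Conditioning on the contacts of all other variables leaves an emulation of a single relay, but a priori only one with constant error probabilities. Its errors cannot simply be added over the variables, because they could all occur on the same event. It is the monotonicity of $F$ in the states of the contacts that limits this overlap and leads to \eqref{budget}.

\medskip
The following form of the theorem is often the easiest to apply.

\begin{definition}
Let $d_0,d_1,\nu\ge1$. A non-empty set $\cR$ of sensitive pairs has \emph{type} $(d_0,d_1,\nu)$ if
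\begin{itemize}
\item every $x\in f^{-1}(0)$ that occurs in $\cR$ occurs in at least $d_0$ of its pairs,
\item every $y\in f^{-1}(1)$ that occurs in $\cR$ occurs in at least $d_1$ of its pairs,
\item at most $|\cR|/\nu$ of its pairs have any given direction.
\end{itemize}
\end{definition}

Two distinct pairs with the same direction share no input. Thus, the first two conditions imply the third with $\nu=\max\{d_0,d_1\}$.

\begin{corollary}\label{cor:type}
If $f$ has a set of sensitive pairs of type $(d_0,d_1,\nu)$, then
\[
\cL(f;\alpha,\beta)\ge c\,\nu\,\Phi\big(\log(d_0/\alpha),\log(d_1/\beta)\big).
\]
\end{corollary}
\begin{IEEEproof}
See Appendix \ref{app:main}.
\end{IEEEproof}

The sensitive pairs are the edges of a graph on $\{0,1\}^n$. Its maximum degree is the \emph{sensitivity} of $f$, and its average degree is the \emph{total influence} of $f$.

\begin{corollary}\label{cor:sens}
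\begin{enumerate}
\item[(i)] If $f$ has sensitivity $k\ge3$, then $\cL(f;\alpha,\beta)=\Omega(k\log k\log\log k)$.
\item[(ii)] If $f$ has total influence $I\ge2$, then $\cL(f;\alpha,\beta)=\Omega(I\log^2 I)$.
\end{enumerate}
\end{corollary}
\begin{IEEEproof}
The edges at a vertex of degree $k$ have type $(k,1,k)$ or $(1,k,k)$. A graph with average degree $I$ has a non-empty subgraph with minimum degree at least $I/2$, whose edges have type $(I/2,I/2,I/2)$. In both cases we apply Corollary \ref{cor:type}.
\end{IEEEproof}

\section{Optimal redundancy}\label{sec:opt}
\subsection{The worst case}
Let $T_{d_0,d_1}$ be the disjunction of $d_0$ conjunctions, each on its own block of $d_1$ variables.

\begin{theorem}\label{thm:worst}
Uniformly in $\alpha,\beta$ and the positive integers $d_0,d_1,s$,
\begin{align}
\cL(T_{d_0,d_1};\alpha,\beta)&=\Theta\Big(d_0d_1\,\Phi\big(\log(d_0/\alpha),\log(d_1/\beta)\big)\Big),\label{tribes}\\
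\max_{f:\,\cL(f)\le s}\cL(f;\alpha,\beta)&=\Theta\Big(s\,\Phi\big(\log(s/\alpha),\log(s/\beta)\big)\Big).\label{worst}
\end{align}
In particular, when $\alpha=\beta$, the maximum in \eqref{worst} is $\Theta(s\log^2(s/\alpha))$.
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:opt}.
\end{IEEEproof}

\myremark With $d_0=n$, $d_1=1$ and $\alpha=\beta=1/3$, \eqref{tribes} shows that the disjunction of $n$ bits needs $\Theta(n\log n\log\log n)$ contacts. Hence, Corollary \ref{cor:sens}(i) cannot be improved.

\subsection{Read-once formulas}
A network is \emph{series-parallel} if it is built from single contacts by series and parallel connections. A function has a \emph{read-once formula} if it is represented by a series-parallel network in which each variable labels exactly one contact. For such functions, substitution is optimal not only in the worst case, but for each function individually.

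\begin{theorem}\label{thm:ro}
Let $f$ be represented by a series-parallel network with contacts $1,\ldots,n$, where contact $i$ is labeled by $x_i$ or $\bar x_i$. Let $\Lambda$ be the infimum of $\sum_{i=1}^n\Phi(a_i,b_i)$ over all $a_i,b_i\ge1$ such that
\begin{equation}\label{program}
\sum_{i\in K}e^{-a_i}\le\alpha\ \text{ for every minimal cut }K,\qquad
\sum_{i\in P}e^{-b_i}\le\beta\ \text{ for every path }P .
\end{equation}
Then $\cL(f;\alpha,\beta)=\Theta(\Lambda)$, uniformly in $f$, $\alpha$ and $\beta$.
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:opt}.
\end{IEEEproof}

We stress that the competing networks in Theorem \ref{thm:ro} are arbitrary, and that the constants do not depend on the depth of the formula.

\subsection{Symmetric functions}
For parity, counting modulo a constant, and constant thresholds, only two orders of growth occur.

\begin{theorem}\label{thm:sym}
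Fix positive integers $k$ and $r$, and let $n$ be sufficiently large. Let $f(x)=g(|x|)$ be non-constant, with $g(j)=g(j+r)$ whenever $k\le j\le n-k-r$. Then, with constants that depend also on $k$ and $r$, we have $\cL(f)=\Theta(n)$ and
\[
\cL(f;1/3,1/3)=
\begin{cases}
\Theta(n\log n\log\log n), & \text{if $g$ is constant on }\{k,\ldots,n-k\},\\
\Theta(n\log^2 n), & \text{otherwise}.
\end{cases}
\]
\end{theorem}
\begin{IEEEproof}
See Appendix \ref{app:opt}.
\end{IEEEproof}

\section{Generalizations}\label{sec:gen}
\subsection{Non-identical contacts}
The proof of Theorem \ref{thm:main} uses only that the contacts are independent, that the law of each of them depends on a single variable, and that all closing probabilities lie in $[\epsilon,1-\epsilon]$. Thus, the lower bounds of Sections \ref{sec:single}--\ref{sec:opt} remain valid, with constants that depend on $\epsilon$, when the designer may select these probabilities separately for each contact.

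\subsection{Series-parallel networks}
The functions in Section \ref{sec:opt} have networks of linear size. One may therefore ask whether the factor $\log^2$ can also multiply a superlinear complexity. We show that it can for series-parallel networks, under a stronger reliability requirement. We call a network \emph{robust} for $(f;\alpha,\beta)$ if it satisfies the two error constraints for all failure probabilities $p'\in[0,p]$ and $q'\in[0,q]$.

\begin{theorem}\label{thm:sp}
\begin{enumerate}
\item[(i)] If $f$ has a set of sensitive pairs of type $(d_0,d_1,1)$, then every series-parallel network that is robust for $(f;\alpha,\beta)$ has size at least
\[
c\,d_0d_1\log(d_0/\alpha)\log(d_1/\beta).
\]
\item[(ii)] When $\alpha=\beta$, the smallest robust series-parallel network for the parity of $n$ bits has size $\Theta(n^2\log^2(n/\alpha))$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
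See Appendix \ref{app:sp}.
\end{IEEEproof}

\myremark Without failures, the series-parallel complexity of parity is $\Theta(n^2)$, where the lower bound is due to Khrapchenko \cite{Khr}. Our proof is a version of his induction that also keeps track of lengths and widths. For other weighted versions of his bound, see \cite{LLS}.

\section{Conclusions and open problems}\label{sec:conc}
We have shown that the redundancy of order $\log^2 s$ in the construction of Moore and Shannon is optimal in the worst case, and we have determined how it changes when the two error levels are arbitrary. For read-once formulas, the optimal size is given, up to a constant factor, by the best division of the two error budgets among the contacts.

Several questions are not answered here. First, we have not determined the constants, as functions of $p$ and $q$. Second, we do not know whether Theorem \ref{thm:ro} extends to all networks in which each variable labels one contact. Third, the proof of Theorem \ref{thm:sp} uses robustness, and it does not cover series-parallel networks tuned to a single pair $(p,q)$. Finally, for unrestricted networks, we do not know whether redundancy of order $\log^2 s$ is ever needed when $s$ is much larger than the number of variables.

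\appendix
\subsection{Proofs for a Single Relay}\label{app:single}
\begin{IEEEproof}[Proof of Proposition \ref{prop:lw}]
All contacts of a shortest path are closed with probability at least $\epsilon^l$. Hence $U\ge\epsilon^l$, which is the first inequality in \eqref{lw1}.

Define the level of a vertex as the smallest number of contacts needed to reach it from the source. For $j\in[l]$, let $K_j$ be the set of contacts between levels $j-1$ and $j$. Along any path, the level goes from $0$ to $l$, does not increase on a wire, and increases by at most one on a contact. Therefore, $K_1,\ldots,K_l$ are disjoint cuts. By independence and convexity,
\[
1-V\le\prod_{j=1}^l\big(1-\epsilon^{|K_j|}\big)\le\exp\Big\{-\sum_{j=1}^l\epsilon^{|K_j|}\Big\}\le\exp\big\{-l\,\epsilon^{m/l}\big\}.
\]
Since $-\log(1-V)\le V/(1-V)$, we obtain $l\,\epsilon^{m/l}\le V/(1-V)$, which is the second inequality in \eqref{lw1}.

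Similarly, a smallest cut gives $V\ge\epsilon^w$. By the integral max-flow min-cut theorem, with unit capacity on contacts and infinite capacity on wires, there are $w$ paths with no common contact. Hence $1-U\le\exp\{-w\,\epsilon^{m/w}\}$, and \eqref{lw2} follows in the same way.
\end{IEEEproof}

The next lemma is stated with enough slack to serve also in the proof of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:price}
Consider a network of size $m$, and let $U,V$ be defined as in Proposition \ref{prop:lw}. If, for some $a,b\ge1$,
\[
U+V\le5/6,\qquad U\le30\sqrt{m\,e^{-a}},\qquad V\le30\sqrt{m\,e^{-b}},
\]
then $m\ge c\,\Phi(a,b)$.
\end{lemma}
\begin{IEEEproof}
Since $U+V<1$, the network is non-trivial and $m\ge1$. By the symmetry between \eqref{lw1} and \eqref{lw2}, we may assume that $a\ge b$, so that
\[
\Phi(a,b)\le 3a^2\qquad\text{and}\qquad\Phi(a,b)\le2a\,(b+\log a).
\]
Let $a_0$ be a sufficiently large constant that depends only on $\lambda$. If $a\le a_0$ or $m\ge a^2$, the claim follows from the first of these inequalities. Otherwise,
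\[
U\le30a\,e^{-a/2}\le e^{-a/4},\qquad V\le\sqrt V\le\sqrt{30a}\;e^{-b/4},\qquad 1-V\ge1/6 .
\]
By \eqref{lw1}, the length satisfies $l\ge a/(4\lambda)$, and therefore
\[
\frac{l\,(1-V)}{V}\ge\frac{\sqrt a\;e^{b/4}}{24\sqrt{30}\,\lambda}\ge a^{1/4}e^{b/4}.
\]
Using \eqref{lw1} again, we conclude that $m\ge a\,(b+\log a)/(16\lambda^2)\ge\Phi(a,b)/(32\lambda^2)$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:single}]
(i) With $l,w$ as in \eqref{dims}, the number of cells is at most
\[
2lw\le2\,(5a+\log b)(5b+\log a)\le52\,\Phi(a,b).
\]
For the error probabilities we use the path-counting argument of Peierls. If $H(a,b)$ conducts, then the grid has a self-avoiding walk of $l$ conducting cells that starts in the first column and whose first step is horizontal. There are at most $w\,3^{l-1}$ such walks. When the literal is false, the probability of this event is therefore at most $w\,(3/20)^l\le w\,e^{-l}$. Since $w\le6ab\le e^{a+2}\,b\le e^{l-a}$, this is at most $e^{-a}$.

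If $H(a,b)$ does not conduct, then by planar duality there is a self-avoiding walk in the dual grid, from the top side to the bottom side, that crosses only non-conducting cells. It has at least $w$ steps, and there are at most $l\,3^{w-1}$ choices for the first $w$ of them. When the literal is true, the probability of this event is at most $l\,e^{-w}\le e^{-b}$, by the symmetric calculation.

(ii) Set $a=|\log\alpha|$ and $b=|\log\beta|$. The upper bound follows from (i). The lower bound follows from Lemma \ref{lem:price} with $\Pro'=\Pro_0$ and $\Pro''=\Pro_1$, since then $U\le e^{-a}$, $V\le e^{-b}$, $U+V\le2/3$ and $m\ge1$.
\end{IEEEproof}

\subsection{Proofs for the General Lower Bound}\label{app:main}
\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
Let $\omega_e$ be the indicator that contact $e$ is closed, let $E_i$ be the set of contacts labeled by $x_i$ or $\bar x_i$, and set
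\[
S_i\equiv\sum_{e\in E_i}\omega_e,\qquad \omega_{-i}\equiv(\omega_e)_{e\notin E_i}.
\]
If $(x,y)$ is a sensitive pair in direction $i$, then $\Pro_x(F=1)<\Pro_y(F=1)$, whereas $\omega_{-i}$ has the same law under $\Pro_x$ and $\Pro_y$. Hence $F$ depends on the contacts in $E_i$, and in particular $m_i\ge1$. We define
\[
\xi(x,y)\equiv\frac{\Cov_x(F,S_i)^2}{\Var_x(S_i)},\qquad
\eta(x,y)\equiv\frac{\Cov_y(F,S_i)^2}{\Var_y(S_i)} .
\]
The pairs that contain a given $x$ have distinct directions, and $S_1,\ldots,S_n$ are independent under $\Pro_x$. Thus, by Bessel's inequality,
\[
\sum_y\xi(x,y)\le\Var_x(F)\le\Pro_x(F=1)\le\alpha .
\]
In the same way, $\sum_x\eta(x,y)\le\Var_y(F)\le\beta$. This proves \eqref{budget}.

We now fix a sensitive pair $(x,y)$ in direction $i$, write $\xi,\eta,m$ for $\xi(x,y),\eta(x,y),m_i$, and set
\[
U\equiv\Pro_x(F=1\mid\omega_{-i}),\qquad V\equiv\Pro_y(F=0\mid\omega_{-i}).
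\]
We denote by $\Pro$ and $\Exp$ the common law of $\omega_{-i}$ and the corresponding expectation.

Call a contact \emph{pivotal} if changing its state changes $F$. Since $F$ is increasing in each $\omega_e$,
\[
\Cov_x(F,\omega_e)=\Var_x(\omega_e)\,\Pro_x(e\text{ is pivotal}).
\]
The Efron--Stein inequality \cite{ES} bounds the variance of a function of independent variables by the sum, over these variables, of its expected conditional variance given all the others. Applied conditionally on $\omega_{-i}$, it gives
\[
U(1-U)=\Var_x(F\mid\omega_{-i})\le\sum_{e\in E_i}\Var_x(\omega_e)\,\Pro_x(e\text{ is pivotal}\mid\omega_{-i}).
\]
Taking expectations and using $\Var_x(S_i)\le m/4$, we obtain
\begin{equation}\label{infl}
\Exp[U(1-U)]\le\Cov_x(F,S_i)\le\tfrac12\sqrt{m\xi},
\qquad\text{and similarly}\qquad
\Exp[V(1-V)]\le\tfrac12\sqrt{m\eta}.
\end{equation}
Every state of the contacts has positive probability and $F$ depends on $E_i$, so the left-hand sides in \eqref{infl} are positive. Hence $\xi,\eta>0$.

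Since $\Exp[U+V]\le\alpha+\beta\le2/3$, Markov's inequality shows that the event $G\equiv\{U+V\le5/6\}$ satisfies $\Pro(G)\ge1/5$. On $G$, both $1-U$ and $1-V$ are at least $1/6$. Therefore, by \eqref{infl},
\[
\Exp\left[\frac{U}{\sqrt{m\xi}}+\frac{V}{\sqrt{m\eta}}\;\middle|\;G\right]\le5\cdot6\cdot\Big(\frac12+\frac12\Big)=30 .
\]
Consequently, there is a value of $\omega_{-i}$ for which
\[
U+V\le5/6,\qquad U\le30\sqrt{m\xi},\qquad V\le30\sqrt{m\eta}.
\]
For this value, replace the closed contacts outside $E_i$ by wires and delete the open ones. The resulting network has size $m$, conducts with probability $U$ under $\Pro_x$, and fails to conduct with probability $V$ under $\Pro_y$. By \eqref{budget}, both $|\log\xi|$ and $|\log\eta|$ exceed $1$, and so \eqref{price} follows from Lemma \ref{lem:price}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary \ref{cor:type}]
At most $|\cR|/d_0$ inputs $x\in f^{-1}(0)$ occur in $\cR$. By \eqref{budget}, the average of $\xi$ over $\cR$ is therefore at most $\alpha/d_0$, and similarly that of $\eta$ is at most $\beta/d_1$. Hence, at least half of the pairs in $\cR$ satisfy both $\xi\le4\alpha/d_0$ and $\eta\le4\beta/d_1$, and these pairs have at least $\nu/2$ distinct directions. For each of them,
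\[
\log(d_0/\alpha)\le|\log\xi|+\log4\le3\,|\log\xi|,\qquad \log(d_1/\beta)\le3\,|\log\eta| .
\]
The claim follows by summing \eqref{price} over these directions and using \eqref{doubling}.
\end{IEEEproof}

\subsection{Proofs for the Optimal Redundancy}\label{app:opt}
\begin{IEEEproof}[Proof of Theorem \ref{thm:worst}]
The function $T_{d_0,d_1}$ is represented by $d_0$ parallel branches with $d_1$ contacts each. Its minimal cuts have $d_0$ contacts and its paths have $d_1$. Thus, the upper bound in \eqref{tribes} follows from Proposition \ref{prop:sub} with $a_e=\log(d_0/\alpha)$ and $b_e=\log(d_1/\beta)$.

For the lower bound, let $\cR$ consist of the pairs $(x,y)$ in which $x$ has exactly one zero in each block and $y$ is obtained by changing one of these zeros. Each such $x$ is in $d_0$ pairs, each such $y$ is in $d_1$ pairs, and all directions are equally frequent. Hence $\cR$ has type $(d_0,d_1,d_0d_1)$, and Corollary \ref{cor:type} applies.

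The upper bound in \eqref{worst} follows from Proposition \ref{prop:sub} with $a_e=\log(s/\alpha)$ and $b_e=\log(s/\beta)$. For the lower bound, let $d=\lfloor\sqrt s\rfloor$, so that $\cL(T_{d,d})\le d^2\le s\le3d^2$. Since $\alpha,\beta\le1/3$,
\[
\log(s/\alpha)\le2\log(d/\alpha),\qquad \log(s/\beta)\le2\log(d/\beta),
\]
and it remains to apply \eqref{tribes} and \eqref{doubling}.
\end{IEEEproof}

The shares in Theorem \ref{thm:main} depend on the input, whereas those in \eqref{program} do not. The next lemma removes this dependence for read-once formulas. Given non-empty compact convex sets $Q_1,\ldots,Q_n\subset[0,\infty)^2$, an \emph{allocation} for $f$ assigns to every sensitive pair in direction $i$ a point $(\xi(x,y),\eta(x,y))\in Q_i$. Its \emph{load} at $x\in f^{-1}(0)$ is $\sum_y\xi(x,y)$, and its load at $y\in f^{-1}(1)$ is $\sum_x\eta(x,y)$.

\begin{lemma}\label{lem:unif}
Let $f$ be as in Theorem \ref{thm:ro}, and let $\sigma,\tau\ge0$. Suppose that some allocation has loads at most $\sigma$ on $f^{-1}(0)$ and at most $\tau$ on $f^{-1}(1)$. Then there are points $(\xi_i,\eta_i)\in Q_i$ such that $\sum_{i\in K}\xi_i\le\sigma$ for every minimal cut $K$, and $\sum_{i\in P}\eta_i\le\tau$ for every path $P$.
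\end{lemma}
\begin{IEEEproof}
We use induction on $n$. For $n=1$ there is a single sensitive pair, and the claim is clear.

Suppose that the network is a parallel connection, so that $f=f_1\vee f_2$ for non-constant functions $f_1,f_2$ on disjoint sets of variables. For $j\in\{1,2\}$, let $\mathcal A_j$ be the set of allocations for $f_j$ whose loads on $f_j^{-1}(1)$ are at most $\tau$. This set is compact and convex. Fixing the variables of $f_2$ to any point of $f_2^{-1}(0)$ turns the given allocation into a member of $\mathcal A_1$, and symmetrically for $\mathcal A_2$. In particular, both sets are non-empty.

Let $\sigma_j$ be the minimum over $\mathcal A_j$ of the largest load on $f_j^{-1}(0)$. Loads are linear in the allocation. Thus, by the minimax theorem, there is a distribution $\mu_j$ on $f_j^{-1}(0)$ under which \emph{every} member of $\mathcal A_j$ has expected load at least $\sigma_j$.

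The load of the given allocation at $(z_1,z_2)\in f_1^{-1}(0)\times f_2^{-1}(0)$ is the sum of two terms. The first is the load at $z_1$ of a member of $\mathcal A_1$ that depends only on $z_2$. The second is the load at $z_2$ of a member of $\mathcal A_2$ that depends only on $z_1$. Averaging with respect to $\mu_1\times\mu_2$ gives
\[
\sigma\ge\sigma_1+\sigma_2 .
\]
We now apply the induction hypothesis to each $f_j$, with $(\sigma_j,\tau)$. A minimal cut of the parallel connection is the union of one minimal cut from each part, and a path lies in one of the parts. This proves the claim.

For a series connection, the same argument applies with the roles of $0$ and $1$, of $\xi$ and $\eta$, and of cuts and paths exchanged.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:ro}]
The upper bound follows from Proposition \ref{prop:sub}, since the false contacts contain a minimal cut whenever $f(x)=0$.

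For the lower bound, consider any network in $\cN(f;\alpha,\beta)$ and the numbers given by Theorem \ref{thm:main}. The function $f$ depends on all of its variables. Let $Q_i\subset(0,1/3]^2$ be the convex hull of the points $(\xi(x,y),\eta(x,y))$ over the sensitive pairs in direction $i$. By Lemma \ref{lem:unif}, there are $(\xi_i,\eta_i)\in Q_i$ such that $a_i=|\log\xi_i|$ and $b_i=|\log\eta_i|$ satisfy \eqref{program}.

By Carath\'eodory's theorem, $(\xi_i,\eta_i)$ is a convex combination of at most three of the original points. One of them, say $(\xi,\eta)$, has weight at least $1/3$, so that $\xi_i\ge\xi/3$ and $\eta_i\ge\eta/3$. Hence $a_i\le3|\log\xi|$ and $b_i\le3|\log\eta|$. By \eqref{doubling} and \eqref{price}, $\Phi(a_i,b_i)\le Cm_i$. Summing over $i$ completes the proof.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:sym}]
We start with the lower bounds. Since $f$ depends on every variable, $\cL(f)\ge n$. If $g(j)\ne g(j+1)$, the pairs between weights $j$ and $j+1$ have type $(n-j,j+1,n)$ or $(j+1,n-j,n)$. One of the two degrees is at least $n/2$, so Corollary \ref{cor:type} gives $\Omega(n\log n\log\log n)$. If $g$ is not constant on $\{k,\ldots,n-k\}$, then by periodicity $j$ can be taken within $r+1$ of $n/2$, and the same corollary gives $\Omega(n\log^2 n)$.

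For the upper bounds, we first represent $h(\min\{|x|,k\})$, where $h:\{0,\ldots,k\}\to\{0,1\}$, by the usual counting network. Its vertices are the sink and the pairs $(i,j)$ with $0\le i\le n$ and $0\le j<k$, the source is $(0,0)$, and
\begin{itemize}
\item a contact $\bar x_i$ joins $(i-1,j)$ to $(i,j)$,
\item a contact $x_i$ joins $(i-1,j)$ to $(i,j+1)$ if $j<k-1$, and to the sink if $j=k-1$ and $h(k)=1$,
\item a wire joins $(n,j)$ to the sink if $h(j)=1$.
\end{itemize}
Each vertex $(i,j)$ has at most one true contact leading backward and at most one leading forward. Hence, the true contacts lead from the source only along the trajectory $(i,x_1+\cdots+x_i)$, until either $i=n$ or the next bit is the $k^{th}$ one. The network therefore represents the stated function, with at most $2kn$ contacts.

If the value is $1$, the true path has at most $k$ contacts with a positive literal and at most $n$ with a negative literal. If the value is $0$, the false contacts that touch the trajectory form a cut. This cut has at most two contacts for each variable up to the $k^{th}$ one, and no others. Thus, it has at most $2n$ positive and at most $2k$ negative contacts. We apply Proposition \ref{prop:sub} with
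\[
(a_e,b_e)=
\begin{cases}
(\log(24n),\log(24k)), & \text{for positive contacts},\\
(\log(24k),\log(24n)), & \text{for negative contacts},
\end{cases}
\]
and obtain a network of size $O(n\log n\log\log n)$ with both error probabilities at most $1/6$. By complementing the literals, the same holds for functions of $\min\{n-|x|,k\}$.

If $g$ equals $0$ (resp. $1$) on $\{k,\ldots,n-k\}$, then $f$ is the disjunction (resp. conjunction) of one function of each of these two kinds. Connecting the two networks in parallel (resp. in series) proves the first upper bound.

In general, $f$ is a combination, by a bounded number of disjunctions and conjunctions, of such functions and of a function of $|x|$ modulo $r$. The latter is represented with $2rn$ contacts by the counting network on $\{0,\ldots,n\}\times\mathbb Z_r$, whose true contacts form $r$ disjoint trajectories. Hence $\cL(f)=O(n)$, and the second upper bound follows from \eqref{worst}.
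\end{IEEEproof}

\subsection{Proofs for Series-Parallel Networks}\label{app:sp}
\begin{IEEEproof}[Proof of Theorem \ref{thm:sp}]
(i) Let $\cR$ be the given set of pairs and $N$ the size of the network. Let $l$ be the largest positive integer such that either $l=1$ or $(2/p)^{l-1}\le d_0/(8\alpha)$. Define $w$ in the same way from $q,d_1,\beta$. By maximality,
\begin{equation}\label{lwsp}
l\ge\frac{\log(d_0/\alpha)}{\log(16/p)},\qquad w\ge\frac{\log(d_1/\beta)}{\log(16/q)} .
\end{equation}

Fix $x\in f^{-1}(0)$ and consider the failure probabilities $(p,0)$. Every path has a false contact, as otherwise the network would always conduct. Among the sets of false contacts of paths, select a maximal family of pairwise disjoint sets with fewer than $l$ elements each, and let $M$ be their number. If $l=1$, then $M=0$. Otherwise, $1-\alpha\le(1-p^{l-1})^M$, so that $M\le2\alpha\,p^{-(l-1)}$. Call a variable \emph{exceptional} for $x$ if it labels a contact in one of the selected sets. The number of exceptional variables is at most $M(l-1)$, which is at most $d_0/4$ by the choice of $l$.

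Give each contact an $x$-cost: $0$ if it is true, $l$ if it is false and its variable is exceptional, and $1$ otherwise. By the maximality of the family, every path has $x$-cost at least $l$.

For $y\in f^{-1}(1)$ we argue in the same way, with the failure probabilities $(0,q)$ and the sets of true contacts of cuts. This gives at most $d_1/4$ exceptional variables for $y$. Give each contact a $y$-cost: $0$ if it is false, $w$ if it is true and its variable is exceptional, and $1$ otherwise. Then every cut has $y$-cost at least $w$.

Let $\cR'$ be the set of pairs in $\cR$ whose direction is exceptional for neither input, so that $|\cR'|\ge|\cR|/2$. For a subnetwork $D$ in the series-parallel decomposition, let $N_D$ be its size, $A_D(x)$ the smallest $x$-cost of its paths, and $B_D(y)$ the smallest $y$-cost of its cuts. We claim that, for all non-negative functions $u$ on $f^{-1}(0)$ and $v$ on $f^{-1}(1)$,
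\begin{equation}\label{khr}
\sum_{(x,y)\in\cR'}\sqrt{u(x)A_D(x)\,v(y)B_D(y)}\le\sqrt{N_D\,\|u\|_1\,\|v\|_1}.
\end{equation}

If $D$ is one contact, a pair contributes only if this contact is false under $x$ and true under $y$. The variable of the contact is then the direction of the pair, and both costs equal $1$. Such pairs share no input, so \eqref{khr} follows from the Cauchy--Schwarz inequality.

If $D$ is the series connection of $D_1$ and $D_2$, then $A_D=A_{D_1}+A_{D_2}$ and $B_D=\min\{B_{D_1},B_{D_2}\}$. Set $u_j=u\,A_{D_j}/A_D$, with $u_j=0$ where $A_D=0$. Then $u_1+u_2\le u$ and
\[
\sqrt{uA_D}=\sqrt{u_1A_{D_1}}+\sqrt{u_2A_{D_2}} .
\]
By induction and the Cauchy--Schwarz inequality, the left-hand side of \eqref{khr} is at most
\[
\sum_{j=1}^2\sqrt{N_{D_j}\|u_j\|_1\|v\|_1}\le\sqrt{N_D\,\|u\|_1\,\|v\|_1}.
\]
A parallel connection is treated in the same way, by splitting $v$ instead of $u$. This proves \eqref{khr}.

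Finally, let $D$ be the whole network, and let $u$ and $v$ be the degrees in $\cR$, so that $\|u\|_1=\|v\|_1=|\cR|$. Then \eqref{khr} gives
\[
\frac{|\cR|}{2}\sqrt{d_0d_1\,lw}\le\sqrt N\,|\cR| ,
\]
i.e., $N\ge d_0d_1\,lw/4$. Together with \eqref{lwsp}, this proves (i).

(ii) The lower bound follows from (i) with $d_0=d_1=n$. For the upper bound, the parity of $2^j$ bits and its complement have series-parallel networks of size $4^j$, by the identity $g\oplus h=(g\wedge\bar h)\vee(\bar g\wedge h)$. Hence the parity of $n$ bits has one of size at most $4n^2$.

We amplify each contact as in \cite{Val}. If a network has both error probabilities at most $\delta$, then two parallel branches, each with two copies of it in series, have both error probabilities at most $4\delta^2$. Starting from a cell and repeating this step $j$ times gives size $O(4^j)$ and error probabilities at most $5^{-2^j}$, for all $p'\le p$ and $q'\le q$. Thus, error probabilities $\alpha/(4n^2)$ are reached with $O(\log^2(n/\alpha))$ contacts. Substituting this network for every contact and applying the union bound completes the proof.
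\end{IEEEproof}

\end{document}
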